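\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\D{\mathbb D}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cS{\mathcal S}\def\cB{\mathcal B}\def\cO{\mathcal O}\def\cF{\mathcal F}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}
\def\Ch{\operatorname{Ch}}\def\eps{\epsilon}

\begin{document}
\title{How far the order conjecture fails in $\cS$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an entire function with three singular values whose
quasiconformal deformations have every order in $(1/2,\infty)$. We also
list all possible sets of orders of an equivalence class, find the sharp
bound for the change of order under a $K$-quasiconformal equivalence, and
describe how the order can vary in a holomorphic family.
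\end{abstract}
\maketitle

\section{Introduction}

The singular set $S(f)$ of a transcendental entire function $f$ is the
smallest closed set containing its critical values and its finite
asymptotic values. As in \cite{EL}, we write $f\in\cB$ if this set is
bounded and $f\in\cS$ if it is finite; $f\in\cS_n$ means that it has
exactly $n$ points. The order of $f$ is
$$\rho(f)=\limsup_{r\to\infty}\frac{\log\log M(r,f)}{\log r},
\qquad M(r,f)=\max_{|z|=r}|f(z)|.$$
Call $f$ and $F$ \emph{$K$-equivalent} if $\psi\circ f=F\circ\phi$ for some
$K$-quasiconformal maps $\psi,\phi$ of the plane, and \emph{equivalent} if
this holds for some $K$. Let $\cO(f)$ be the set of orders of all functions
equivalent to $f$. Epstein's order conjecture predicted that $\cO(f)$ is a
single point when $f\in\cS$. Bishop \cite{Bi} disproved it in $\cS_3$. We
determine all the possibilities.

\begin{thm}\label{T1}
Let $n\ge3$. The sets $\cO(f)$ with $f\in\cS_n$ are exactly
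\begin{enumerate}
\item the single points of $[1/2,\infty]$,
\item the intervals $(\rho_1,\rho_2)$ with $1/2\le\rho_1<\rho_2\le\infty$,
\item the intervals $[\rho_1,\rho_2)$ with $1/2<\rho_1<\rho_2\le\infty$.
\end{enumerate}
No other sets occur for $f\in\cB$. In particular, some $f\in\cS_3$ has
$\cO(f)=(1/2,\infty)$, and no class has a larger set of orders.
\end{thm}

Thus the conjecture is true for functions of order $1/2$ and fails at every
larger finite order. Epstein and Rempe-Gillen \cite{ER} showed that it
holds in $\cS_2$ and for functions in $\cS$ with the area property, and
that it fails in $\cB$. In Bishop's example the order at least doubles. His
extremal length estimate shows that $\cO(f)$ is unbounded, but the orders
are not computed. The known general restrictions were $\rho\ge1/2$ in $\cB$
and $1/K\le\rho(F)/\rho(f)\le K$ for $K$-equivalent functions, a
consequence of Mori's theorem (see \cite{Bi,ER}). The sharp form is as
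follows.

\begin{thm}\label{T2}
Let $K>1$ and $\rho_1,\rho_2\in(1/2,\infty)$. There are $K$-equivalent
functions in $\cB$ with orders $\rho_1$ and $\rho_2$ if and only if
\begin{equation}\label{sharp}
\frac1K\le\frac{2\rho_2-1}{2\rho_1-1}\le K.
\end{equation}
There are such functions in $\cS$ if and only if both inequalities are
strict, and they can then be taken in $\cS_3$.
\end{thm}

Behind both results is a description of the order as a function of a
parameter. A \emph{holomorphic family} over a disk centered at $0$ consists
of entire functions $f_\lambda=\psi_\lambda\circ f_0\circ\phi_\lambda^{-1}$,
where $\psi_\lambda,\phi_\lambda$ are quasiconformal, equal the identity for
$\lambda=0$, and depend holomorphically on $\lambda$ at each point. A
\emph{Schur function} is a holomorphic map from the unit disk $\D$ to
$\overline\D$.

\begin{thm}\label{T3}
For a function $\varrho:\D\to[1/2,\infty]$ the following are equivalent.
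\begin{enumerate}
\item There is a holomorphic family in $\cB$ over $\D$ with
$\rho(f_\lambda)=\varrho(\lambda)$.
\item For each $r<1$ there is a holomorphic family in $\cS_3$ over
$\{|\lambda|<r\}$ with $\rho(f_\lambda)=\varrho(\lambda)$.
\item There is a nonempty family $\cF$ of Schur functions such that
$$1/\varrho(\lambda)=1+\inf_{\omega\in\cF}\re\omega(\lambda).$$
\end{enumerate}
\end{thm}

One cannot take $r=1$ in (2). The function $1/\varrho=1+\re\lambda$ would
give equality in \eqref{sharp}, so it does not occur in $\cS$ over the whole
disk. We do not decide which of the functions in (3) do occur in $\cS$ over
the whole disk.

Several of the ideas have earlier sources. Deriving sharp bounds from a
holomorphic motion is Astala's method \cite{As}, and complex exponents that
record both stretching and rotation are used in \cite{AIPS}. Theorem
\ref{T3} is an analogue of the description of dimension by inf-harmonic
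functions due to Fuhrer, Ransford and Younsi \cite{FRY}. Push-forwards of
quadratic differentials are related to the order in \cite{ER}, and the
cancellation in Section \ref{strict} is in the spirit of \cite{Mc}.
Realizing a Herglotz function by layers is familiar in the theory of
composites \cite{Mi}. From \cite{Bi} we take the idea of stretching an
annulus that lifts to a long strip. Our surgery is related to
quasiconformal folding \cite{Bi2}, to the interpolation of powers in
\cite{BuL}, and to Runge approximation with control of critical values
\cite{BiL}, but it does not use the theorems of those papers.

We write $\D_r=\{|z|<r\}$, and use $\lesssim$ and $\simeq$ for inequalities
up to constant factors. Logarithmic area means $dxdy/|z|^2$. The critical
points of a quasiregular map are its branch points. Standard facts about
quasiconformal maps can be found in \cite{Ah,AIM}: compactness,
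quasisymmetry, H\"older continuity, and the measurable Riemann mapping
theorem with parameters. We also use the fact that in a holomorphic family
over $\D_r$, the map $\psi_\lambda$ is
$\frac{r+|\lambda|}{r-|\lambda|}$-quasiconformal.

\section{The basic idea}\label{idea}

Let $\Sigma=\{x+iy:0\le y\le1\}$ and $\Theta(z)=e^{\pi z}$. Gluing $x$ to
$x+i$ turns $\Sigma$ into a cylinder on which $\cos\Theta$ is well defined.
In the coordinate $\Theta^2$ this is the function $\cos\sqrt z$, of order
$1/2$. We will cut the cylinder along its seam and insert bands in which
the dilatation created by $\psi$ is known on average. First we compute the
effect of ideal bands.

A \emph{layering} consists of a real number $b$, finitely many heights
$h_j>0$, and angles $\vartheta_j$. Put $h=\sum h_j$ and
$Z=\C/(b+i(1+h))\Z$. We view $Z$ as $\Sigma$ with horizontal bands of
heights $h_j$ stacked on top. Given $k\in\D$, consider the dilatation that
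is $0$ on $\Sigma$ and $e^{i\vartheta_j}k$ on the $j$th band. It is the
dilatation of $\Psi(x+iy)=x+i\int_0^yp$, where $p=1$ on $\Sigma$ and
$p=(1-e^{i\vartheta_j}k)/(1+e^{i\vartheta_j}k)$ on the $j$th band. This map
sends the period of $Z$ to $i(1+P(k))$, where
\begin{equation}\label{P}
P(k)=-ib+\sum_jh_j\frac{1-e^{i\vartheta_j}k}{1+e^{i\vartheta_j}k}.
\end{equation}
Hence $\phi=\exp(2\pi\Psi/(1+P(k)))$ is a quasiconformal map of $Z$ onto
$\C\setminus\{0\}$ with the given dilatation, and
\begin{equation}\label{model}
\log|\phi(x)|=\pi x\,\re\frac2{1+P(k)},\qquad x\in\R.
\end{equation}

Since $\log\log|\cos\Theta|$ grows like $\pi x$, we expect the reciprocal of
the order to be $\re\,2/(1+P(k))$. By the Herglotz formula, the sums
\eqref{P} approximate every holomorphic function with non-negative real
part. So the functions $2/(1+P)-1$ approximate every Schur function.
Sections \ref{example}--\ref{main} carry out this plan. Before that, we
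show that nothing else can happen.

\section{Restrictions on the order}\label{restrict}

Let $f\in\cB$, and let $R$ exceed $|f(0)|$ and the moduli of the singular
values. On each component of $\{|f|>R\}$, a branch of $\log f$ is a
conformal map onto $\{\re\zeta>\log R\}$ \cite[Section 2]{EL}. Write its
inverse as $e^{\tau(\zeta)}$. The image of $\tau$ is disjoint from its
translate by $2\pi i$, so Koebe's theorem gives
\begin{equation}\label{koebe}
|\tau'(\zeta)|\le4\pi/(\re\zeta-\log R).
\end{equation}
The next lemma is a version of the classical length-area estimate for
spiraling tracts.

\begin{lemma}\label{area}
Let $\gamma$ be a curve along which a continuous branch $\zeta(t)$ of
$\log f(\gamma(t))$ satisfies $\re\zeta(t)\simeq|\zeta(t)|\simeq e^t$. Then
$\log\gamma(t)=O(t)$. Suppose that $t\to\infty$ through values with
$\max_{s\le t}|\gamma(s)|\lesssim|\gamma(t)|$. Then for each $R'$ the set
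$\{1<|z|<|\gamma(t)|,\ |f(z)|>R'\}$ has logarithmic area at least
$\pi|\log\gamma(t)|^2/t-o(t)$.
\end{lemma}

\begin{proof}
By \eqref{koebe}, $\log\gamma(s)=\tau(e^s)+O(1)=O(s)$. Fix $\delta>0$. For
$|\alpha|<\pi/2-\delta$ we likewise have
$\tau(e^{s+i\alpha})=\log\gamma(s)+O_\delta(1)$. So if $s_0$ is large,
$e^\tau$ maps the sector of points $e^{s+i\alpha}$ with $s_0<s<t$
injectively into $\{1<|z|<C_\delta|\gamma(t)|,\ |f|>R'\}$. By
Cauchy--Schwarz, the logarithmic area of the image is
$$\iint|\partial_s\tau(e^{s+i\alpha})|^2\,ds\,d\alpha\ge
(\pi-2\delta)\frac{|\log\gamma(t)|^2}t-O_\delta(1).$$
The part with $|z|\ge|\gamma(t)|$ has area $O_\delta(1)$, and $\delta$ is
arbitrary.
\end{proof}

\begin{prop}\label{envelope}
For each holomorphic family in $\cB$ over $\D$ there is a compact family
$\cF$ of Schur functions such that
$1/\rho(f_\lambda)=1+\min_{\omega\in\cF}\re\omega(\lambda)$.
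\end{prop}

\begin{proof}
We may assume that $\phi_\lambda$ fixes $0$ and $1$. Choose one of the maps
$\tau$ for $f=f_0$, and set $\gamma(t)=\exp\tau(e^t)$. For large $r$, let
$t_r$ be the first time that $|\gamma|=r$. Put $z_r=\gamma(t_r)$ and
$T_r=\log\log M(r,f)$, so that $T_r\ge t_r$. Take a branch of
$\log\phi_\lambda(\gamma(t))$ that is continuous in $(\lambda,t)$, and define
$$\beta_r(\lambda)=T_r^{-1}\log\phi_\lambda(z_r).$$
These functions are holomorphic and bounded at $0$. On any compact set they
have positive real part for large $r$. So the set $\cF$ of locally uniform
limits of $\beta_r-1$ as $r\to\infty$ is nonempty and compact.

Fix $\lambda$. By quasisymmetry, $\phi_\lambda(\D_r)$ lies between two disks
about $0$ with radii comparable to $|\phi_\lambda(z_r)|$. By H\"older
continuity, $\log\log|\psi_\lambda(w)|=\log\log|w|+O(1)$ for large $w$.
Therefore
$$1/\rho(f_\lambda)=\liminf_{r\to\infty}\re\beta_r(\lambda)
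=1+\min_{\omega\in\cF}\re\omega(\lambda).$$

It remains to show that $|\omega|\le1$. By compactness of quasiconformal
maps, $\log\psi_\lambda$ changes by $O(1)$ along $[w,2w]$ for large $w>0$.
Hence $\log\psi_\lambda(\exp e^t)$ has real part and modulus comparable to
$e^t$. So Lemma \ref{area} applies to $f_\lambda$ and
$\phi_\lambda\circ\gamma$ at the times $t_r$. The whole annulus
$1<|z|<|\phi_\lambda(z_r)|$ has logarithmic area
$2\pi T_r\re\beta_r(\lambda)$. Since $t_r\le T_r$, we get
$2\re\beta_r(\lambda)\ge|\beta_r(\lambda)|^2-o(1)$. In the limit this says
$|\omega(\lambda)|\le1$.
\end{proof}

\begin{cor}\label{necessary}
If $f,F\in\cB$ are $K$-equivalent, then $2\rho(F)-1\le K(2\rho(f)-1)$.
Moreover, $\cO(f)$ is one of the sets listed in Theorem \ref{T1}.
\end{cor}

\begin{proof}
Let $K>1$ and $\kappa=(K-1)/(K+1)$. Multiplying the dilatations of $\psi$
and $\phi$ by $\lambda/\kappa$ gives a holomorphic family with $f_0=f$ and,
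up to affine maps, $f_\kappa=F$. By Proposition \ref{envelope},
\begin{equation}\label{maxq}
2\rho(f_\lambda)-1=\max_{\omega\in\cF}q(\omega(\lambda)),\qquad
q(w)=\frac{1-\re w}{1+\re w}.
\end{equation}
In $\D$ we have $|d\log q|\le2|dw|/(1-|w|^2)$. So the Schwarz lemma gives
$q(\omega(\kappa))\le Kq(\omega(0))$; this is trivial if $\omega$ is a
unimodular constant. The inequality follows. In particular, the orders
$1/2$ and $\infty$ are invariant.

The order is continuous in the family, so $\cO(f)$ is an interval. Suppose
that $\rho(f)$ is its largest element, and choose $\omega\in\cF$ attaining
the minimum in Proposition \ref{envelope} at $\lambda=0$. Then
$$1+\re\omega(\lambda)\ge1/\rho(f_\lambda)\ge1/\rho(f)=1+\re\omega(0).$$
By the minimum principle $\omega$ is constant, so $\rho(F)=\rho(f)$. Thus
$\cO(f)$ is either a point or an interval in $(1/2,\infty)$ with no largest
element.
\end{proof}

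\section{Equality fails in $\cS$}\label{strict}

In this section $f\in\cS$ and $X=\C\setminus S(f)$.

\begin{lemma}\label{contract}
There is $c=c(f)<1$ with the following property. Suppose that
$\psi_\lambda$ has dilatation $\lambda\mu$, where $|\mu|\le1$ and $\mu$ has
compact support in $X$. Then every $\omega$ constructed in Proposition
\ref{envelope} satisfies $|\omega'(0)|\le c\,(1-|\omega(0)|^2)$.
\end{lemma}

\begin{proof}
Let $r\to\infty$ along a sequence with $\beta_r-1\to\omega$. For $w\in X$ put
$$Q_r(w)=\frac1{T_r}\sum\Big(\frac{z'(w)}{z(w)}\Big)^2,\qquad
m_r(w)=\frac1{T_r}\sum\Big|\frac{z'(w)}{z(w)}\Big|^2,$$
where the sums are over the branches $z(w)$ of $f^{-1}$ with $1<|z(w)|<r$.
If $\nu$ is the pullback of $\mu$ by $f$, then \cite[Chapter V]{Ah}
$$\partial_\lambda\log\phi_\lambda(z)\big|_{\lambda=0}
=\frac1\pi\iint\frac{(1-z)\,\nu(\zeta)}{\zeta(\zeta-1)(\zeta-z)}
=\frac1\pi\iint_{1<|\zeta|<|z|}\frac{\nu(\zeta)}{\zeta^2}+O(1).$$
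Changing variables gives $\beta_r'(0)=\frac1\pi\iint\mu Q_r+o(1)$.

Let $\Delta$ be a disk whose double lies in $X$. At most one branch takes
the value $0$ on the double. For the others, $\log z(w)$ is univalent there
and its image contains no disk of radius greater than $\pi$. By Koebe's
theorem, $\log z(w)$ varies by $O(1)$ on $\Delta$, and $\sup_\Delta|z'/z|^2$
is bounded by a constant times the logarithmic area of $z(\Delta)$. Hence
the branches whose images come within a bounded logarithmic distance of
$|z|=1$ or $|z|=r$ contribute $O(1/T_r)$ to either sum. The rest of $Q_r$ is
holomorphic on $\Delta$ and is $O(T_r^{-1}\log r)=O(1)$.

After passing to a subsequence, $Q_r$ therefore converges locally uniformly
to a holomorphic function $Q$ on $X$. We have $|Q|\le m:=\liminf m_r$ and
\begin{equation}\label{deriv}
\pi|\omega'(0)|\le\|Q\|:=\iint_X|Q|.
\end{equation}
By Lemma \ref{area},
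$\iint_{|w|<R'}m_r\le2\pi\re\beta_r(0)-\pi|\beta_r(0)|^2+o(1)$ for every
$R'$. Fatou's lemma now gives
\begin{equation}\label{mass}
\iint_Xm\le\pi(1-|\omega(0)|^2).
\end{equation}

Let $A_s=\{e^{s+1}R<|w|<e^{s+2}R\}$. The integrable holomorphic functions on
$X$ form a finite dimensional space of rational functions that are
$O(|w|^{-3})$ at infinity. Hence, with constants depending only on $f$,
$$\iint_{A_0}|Q|\gtrsim\|Q\|,\qquad\iint_{A_s}|Q|\lesssim e^{-s}\|Q\|.$$
The function $m$ cannot decay this fast. Every branch over $A_0$ has the
form $z=e^{\tau(\zeta)}$ with $e^\zeta=w$, and then $wz'/z=\tau'(\zeta)$. By
Koebe's theorem, $|\tau'(\zeta+s)|\gtrsim(1+s)^{-3}|\tau'(\zeta)|$ and
$\tau(\zeta+s)-\tau(\zeta)=O_s(1)$. The branches near the two boundary
circles are negligible as before, so
$$\iint_{A_s}m\gtrsim(1+s)^{-6}\iint_{A_0}m\gtrsim(1+s)^{-6}\|Q\|.$$
For a large fixed $s$ we conclude that $\iint_{A_s}(m-|Q|)\ge\eta\|Q\|$,
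where $\eta>0$ depends only on $f$. Thus $\iint_Xm\ge(1+\eta)\|Q\|$, and the
lemma follows from \eqref{deriv} and \eqref{mass}.
\end{proof}

We need one fact from \cite[Section 2]{ER}: in an equivalence
$\psi\circ f=F\circ\phi$, the map $\psi$ may be replaced by any
quasiconformal map isotopic to it relative to $S(f)$, after a corresponding
change of $\phi$. It follows that
\begin{equation}\label{isotopy}
\begin{gathered}
\text{for any $K'>K$, a $K$-equivalence can be replaced by a}\\
\text{$K'$-equivalence with $\psi$ conformal near $S(f)\cup\{\infty\}$.}
\end{gathered}
\end{equation}
Indeed, restrict the dilatation of $\psi$ to a large compact subset of $X$
and solve the Beltrami equation. Then restore the values on $S(f)$ by a map
of small dilatation that is a translation near each point and the identity
near infinity. The result is close to $\psi$ in the spherical metric, and
hence isotopic to it relative to $S(f)$.

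\begin{cor}\label{strictcor}
If $f,F\in\cS$ are $K$-equivalent, $K>1$ and $1/2<\rho(f)<\infty$, then
$2\rho(F)-1<K(2\rho(f)-1)$.
\end{cor}

\begin{proof}
Apply \eqref{isotopy}, and repeat the proof of Corollary \ref{necessary}
with $\kappa'=(K'-1)/(K'+1)$. Suppose that $\omega\in\cF$ is not constant,
and compose it with an automorphism of $\D$ to get $\tilde\omega$ with
$\tilde\omega(0)=0$. By Lemma \ref{contract}, $|\tilde\omega'(0)|\le c$. The
Schwarz lemma for $\tilde\omega(\lambda)/\lambda$ gives
$|\tilde\omega(\kappa')|\le\kappa'(\kappa'+c)/(1+c\kappa')$. This bound is
less than $(K-1)/(K+1)$ when $K'$ is close to $K$. So
$q(\omega(\kappa'))\le K''q(\omega(0))$ for some $K''<K$ independent of
$\omega$. Now use \eqref{maxq}.
\end{proof}

\section{A periodic example}\label{example}

We now build the pattern that will fill the bands of Section \ref{idea}. We
repeatedly use smooth cutoffs to pass from one holomorphic function to
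another. If their difference and its derivative are small compared with the
derivative of either function where the cutoff varies, then the result has
small dilatation and no critical points there.

Applying cutoffs to the two terms of $w+w^2$ gives a large integer
$\Lambda\in4\Z$ and a $2$-quasiregular map $D$ with $D(w)=w$ for
$|w|\le1/\Lambda$ and $D(w)=w^2$ for $|w|\ge\Lambda$, whose only critical
value is $-1/4$. Let $r_j=\Lambda^{-4/2^j}$, and define $A:\D\to\C$ by
$$A(w)=\pi\Lambda^4w\quad(|w|\le r_0),\qquad
A(w)=\pi\Lambda^{3j+1}D(\Lambda^3w^{2^j})\quad(r_j\le|w|\le r_{j+1}).$$
On $|w|=r_j$ both formulas that apply give $\pi\Lambda^{3j+4}w^{2^j}$. So
$A$ is $2$-quasiregular. Its critical values $-\pi\Lambda^{3j+1}/4$ lie in
$\pi\Z$.

For $0<\eps\le1$, put $\eps'=\eps/(\pi\Lambda^4)$ and $H=\log(2/\eps')$. On
the strip $|y|\le H$, let $v(z)=\eps'\cos z$ for $|y|\le H-1$. In the two
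remaining strips, cut off the smaller exponential so that $v$ is even,
$2\pi$-periodic, and equal to $\frac12\eps'e^{\mp iz}$ on $y=\pm H$. Then
$v$ is $2$-quasiregular, has critical values $\pm\eps'$, and has modulus $1$
on the boundary. Extend $v$ with period $2iH$, ignoring the boundary lines,
and set
$$G=\cos\circ A\circ v.$$
In the strip, $G(z)=\cos(\eps\cos z)$ wherever $|\eps\cos z|\le\pi$.

We also need a finite version of $v$. Consider a rectangle
\begin{equation}\label{rect}
[j\pi,j'\pi]\times[(2l-1)H,(2l+1)H],\qquad j,j',l\in\Z,\quad(j'-j)\pi>4H.
\end{equation}
Fold each vertical side onto itself about its midpoint. The quotient is a
closed disk, and by symmetry $v$ descends to a proper map from its interior
onto $\D$. A square folded in this way can be mapped to an ordinary square
by a fixed piecewise affine homeomorphism that is the identity on the side
opposite the fold. So the open rectangle carries a proper map onto $\D$ that
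has critical values $\pm\eps'$, is quasiregular with an absolute constant,
and equals $v$ outside the two end squares.

Let $\psi$ be a $K$-quasiconformal map of the plane. The dilatation
$\mu_\psi$ of $\psi\circ G$ is doubly periodic. So its Beltrami equation has
a $4K$-quasiconformal solution of the form
\begin{equation}\label{Phi}
\Phi_\psi(z)=z+k\bar z+O(1).
\end{equation}
By compactness, the error is bounded in terms of $K$ and $\eps$. This
defines the \emph{average dilatation} $k=k_\eps(\psi)$, and
$|k|\le(4K-1)/(4K+1)$. With $\sigma=(1-k)/(1+k)$, the map $\Phi_\psi$ sends
the periods $2\pi$ and $2iH$ to a common multiple of $2\pi$ and $2iH\sigma$.

For $\lambda\in\D$, put $\xi=(1-\lambda)/(1+\lambda)$ and
\begin{equation}\label{stretch}
\psi_\lambda(w)=1+(w-1)|w-1|^{\xi-1}\qquad(|w-1|<1),
\end{equation}
with $\psi_\lambda(w)=w$ elsewhere. From now on $\psi_\lambda$ denotes this
map. The function $k_\eps(\psi_\lambda)$ is holomorphic in $\lambda$, since
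the ratio of the periods is.

\begin{lemma}\label{limits}
As $\eps\to0$, $k_\eps(\psi_\lambda)\to\lambda$ locally uniformly in $\D$.
For fixed $\eps$, $\re\sigma\to\infty$ as $\lambda\to-1$ along the real axis.
\end{lemma}

\begin{proof}
Where $|G-1|<1$ and $G$ is holomorphic, the dilatation of
$\psi_\lambda\circ G$ is $-\lambda\overline{G'/(G-1)}\big/(G'/(G-1))$. As
$\eps\to0$, both $\eps\cos z$ and $G'/(G-1)\pm2i$ tend to $0$ uniformly on
$\sqrt H\le\pm y\le H-\sqrt H$. So after rescaling the plane by $1/H$, the
dilatations tend to $\lambda$ locally in measure, and the normalized
solutions tend to $z+\lambda\bar z$. Evaluating at the rescaled periods $2i$
and $2\pi\lfloor H\rfloor/H$ gives $\sigma\to\xi$, that is, $k\to\lambda$.
The convergence is locally uniform by Vitali's theorem.

The annulus $1/2<|w-1|<1$ lifts under $\cos$, with degree two, to an annulus
in $\overline\D_{\pi/2}$ that surrounds $[-\eps,\eps]$. This in turn lifts
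under $\eps\cos z$ to an annulus in $\{0<y<H\}/2\pi\Z$ that is homotopic to
the horizontal circle. For real $\lambda$ its image under $\Phi_{\psi_\lambda}$
has modulus $\xi\log2/(4\pi)$. That modulus is at most $H\re\sigma/\pi$, and
$\xi\to\infty$.
\end{proof}

Small copies of the pattern act like the ideal bands.

\begin{lemma}\label{average}
Fix $\eps$, a layering, $K\ge1$ and $\delta>0$. Then there is $m$ with the
following property. Let $c\ge m$ and $x_0\in\R$, and let $\psi$ be
$K$-quasiconformal. Let $\nu$ be $0$ on $\Sigma$, and on the $j$th band let
it be the pullback of $\mu_\psi$ by $z\mapsto ce^{-i\vartheta_j/2}z$. Suppose
that $\phi$ is a $K$-quasiconformal embedding of the $m$-neighborhood of
$x_0$ in $Z$ into $\C\setminus\{0\}$, that it maps the upward closed geodesic
through $x_0$ to a loop of winding number $1$, and that its dilatation is
$\nu$ off a set of area at most $1/m$. Then
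$$\Big|\log\Big|\frac{\phi(x_0+1)}{\phi(x_0)}\Big|
-\pi\re\frac2{1+P(k_\eps(\psi))}\Big|<\delta.$$
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\phi_m$ with $m\to\infty$. Translate
$x_0$ to $0$ and normalize by $\phi_m(0)=1$. Along a subsequence,
$k_\eps(\psi)\to k\in\D$ and $\phi_m$ converges locally uniformly on $Z$. The
winding condition rules out a constant limit, so the limit $\phi$ is a
quasiconformal embedding of $Z$ into $\C\setminus\{0\}$.

On the $j$th band, $\nu$ is the dilatation of a rescaled, rotated and
translated copy $\Phi_m$ of \eqref{Phi}. These copies converge uniformly to
$z+e^{i\vartheta_j}k\bar z$. The maps $\phi_m\circ\Phi_m^{-1}$ are uniformly
quasiconformal, and locally they are conformal off sets whose area tends to
$0$. So their limit is conformal, and $\phi$ has dilatation
$e^{i\vartheta_j}k$ on this band. Likewise $\phi$ is conformal inside
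$\Sigma$. Thus $\phi$ differs from the map of Section \ref{idea} by a
conformal embedding of $\C\setminus\{0\}$ into itself with winding number
$1$, that is, by a constant factor. Now \eqref{model} gives a contradiction.
\end{proof}

\section{Filling in a block}\label{block}

The next lemma joins finitely many copies of the pattern into one map with
simple boundary values and no new critical values after composing with the
cosine. The quasiconformal constant does not depend on the number of copies.

\begin{lemma}\label{fill}
Let $B$ be a closed Jordan domain. Let $e^{i\theta}:\partial B\to\partial\D$
be the boundary map of a $K_1$-quasiconformal map $E$ from a collar of
$\partial B$ in $B$ onto an annulus $\{a_0<|w|\le1\}$. Let $V_j$ be finitely
many disjoint Jordan domains with closures inside $B$, and let
$v_j:V_j\to\D$ be proper $K_1$-quasiregular maps with critical values
$\pm\eps'$. Let $\eps'<r<1$. For every large integer $N$ there are an integer
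$d=d(N)$ and a $K_2$-quasiregular map $u:B\to\overline\D_N$ such that
\begin{enumerate}
\item $u=Ne^{id\theta}$ on $\partial B$, and $u$ is locally injective near
$\partial B$;
\item $u=A\circ v_j$ on $v_j^{-1}(\D_r)$;
\item the critical values of $u$ lie in
$(\pi\Z\cup\{\pm\eps\})\cap\overline\D_{N/2}$.
\end{enumerate}
Here $K_2$ depends only on $K_1$. The function $d(N)$ is non-decreasing and
unbounded, and $d(2N)\le2d(N)$.
\end{lemma}

\begin{proof}
Shrink the collar so that it misses every $V_j$. Follow each $v_j$ by
$w\mapsto w\max(1,|w|/r)$. This makes $v_j$ a proper map onto $\D_{1/r}$ and
does not change it where $|v_j|\le r$. After a $2K_1$-quasiconformal change
of coordinate, we may assume that $E$ and all $v_j$ are holomorphic. Attach
$\{|w|\ge1\}$ to $B$ by means of $E$, and uniformize. We may then also assume
that $E$ extends conformally to the exterior of $B$, with $E(\infty)=\infty$.

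\emph{Step 1: a proper map extending the $v_j$.} Fix $1<s_1<s_2<1/r$. The
sets $X_j=\{|v_j|\le s_2\}$ are disjoint closed Jordan domains. By Runge's
theorem there is a polynomial $p_0$ as close as we like to $v_j$ on a
neighborhood of each $X_j$. Let $F_l$ be the Faber polynomial of degree $l$,
that is, the polynomial part of $E^l$ at infinity. Fix $a_0<a_1<a_2<1$.
Cauchy's formula on the curve $|E|=a_1$ shows that $F_l=O(a_1^l)$ near the
$X_j$ and that $F_l-E^l=O(a_1^l)$ near $\partial B$. So for large $l$, the
polynomial $p_0+a_2^{-l}F_l$ is close to $v_j$ near $X_j$ and equals
$(E/a_2)^l+O(1)$ near $\partial B$. Cutoffs now give a $2$-quasiregular map
$p$ on $B$ with $p=v_j$ on $\{|v_j|\le s_1\}$ and $p=(E/a_2)^l$ near
$\partial B$. We take $l$ so large that $a_2^{-l}>s_1$.

\emph{Step 2: moving the new critical values out of $\overline\D$.} Choose
$s\in(1,s_1)$ that is not the modulus of a critical value of $p$. Let
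$\chi_1$ be a radial cutoff equal to $1$ near $\overline\D_s$ and to $0$ off
$\D_{s_1}$. Let $\chi_2$ be one equal to $0$ on $\overline\D$ and to $1$ near
$\{|w|\ge s\}$. For large $n$, the maps
$$g_0(w)=2\chi_1(w)+(w/s)^n,\qquad g_1(w)=\chi_1(w)\,w+\chi_2(w)(w/s)^n$$
are $2$-quasiregular, and they agree off $\D_{s_1}$. The only critical value
of $g_0$ is $2$. The critical values of $g_1$ are those of $w+(w/s)^n$, and
their moduli tend to $s$ as $n\to\infty$. At each critical value of $p$, the
map $g_0$ tends to $2$ or to $\infty$.

Fix a large $n$. Set $q=g_1\circ p$ on the sets $\{|v_j|\le s_1\}$ and
$q=g_0\circ p$ elsewhere. Then $q=v_j$ on $\{|v_j|\le1\}$, and
$q=Re^{iln\theta}$ on $\partial B$ for some $R>1$. Apart from $\pm\eps'$, the
critical values of $q$ form a finite subset $W$ of $\{1<|w|<R\}$.

\emph{Step 3: moving them into $\pi\Z$.} Let $N_m=\pi\Lambda^{3m+4}R^{2^m}$,
and define $m$ by $N_m\le N<N_{m+1}$. Let $A_N=A$ for $|w|\le r_m$, and
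$$A_N(w)=\pi\Lambda^{3m+4}w^{2^m}(|w|/r_m)^{t2^m}\qquad(|w|\ge r_m).$$
On $|w|=R$ the modulus is $N_m$ for $t=0$ and $\Lambda N_{m+1}$ for $t=1$. So
we can choose $t\in[0,1]$ to make it $N$. Then $A_N$ is $2$-quasiregular.

The map $A_N$ is real on the rays $\arg w\in2^{-m}\pi\Z$, and for $|w|\ge1$
its radial derivative has modulus at least $\Lambda^{3m}$. Hence, as
$N\to\infty$, every point of $W$ lies within $o(1)$ of $A_N^{-1}(\pi\Z)$.
For large $N$ there is therefore a $2$-quasiconformal map $\eta$ that moves
$W$ into $A_N^{-1}(\pi\Z)$ and is the identity outside fixed small disks
about $W$, with closures in $\{1<|w|<R\}$.

Put $u=A_N\circ\eta\circ q$ and $d=2^mln$. Then (1) and (2) hold for large
$N$. So does (3), because $A(\pm\eps')=\pm\eps$ and $|A_N|=o(N)$ on compact
subsets of $\D_R$. The claims about $d$ follow from $N_{m+1}>2N_m$.
\end{proof}

\section{The main construction}\label{main}

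If $g$ is quasiregular and $\psi$ is quasiconformal on $\C$, then there is a
unique quasiconformal $\phi$ fixing $0$ and $1$ such that
$f_\psi=\psi\circ g\circ\phi^{-1}$ is entire.

\begin{prop}\label{construct}
Let $0<\eps_n\le1$, and let $\omega_n$ be Schur functions with
$\inf_n\re\omega_n(0)>-1$. There is a quasiregular map $g:\C\to\C$ that has
no finite asymptotic values, whose critical values are $\pm1$ and the numbers
$\cos\eps_n$, and such that
\begin{equation}\label{formula}
1/\rho(f_\psi)=1+\liminf_{n\to\infty}\re\omega_n(k_{\eps_n}(\psi))
\end{equation}
for every quasiconformal $\psi$ that is conformal near infinity.
\end{prop}

\begin{proof}
Apply the Herglotz formula to $(1-\omega_n)/(1+\omega_n)$. It gives
layerings whose functions \eqref{P} satisfy
\begin{equation}\label{approx}
\Big|\frac2{1+P_n(k)}-1-\omega_n(k)\Big|<\frac1n\qquad(|k|\le1-1/n).
\end{equation}
By the hypothesis on $\omega_n(0)$, we can arrange that $|b|+h\le C_0$ for
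all $n$. Below, ``uniform'' means depending only on $C_0$. Let $m_n$ be given
by Lemma \ref{average} for $\eps_n$, the $n$th layering, $K=n$ and
$\delta=1/n$.

\emph{The surface.} Put $C_1=2C_0+1$. Choose $\ell=\ell_n\ge4n(m_n+C_1)$
such that $L=e^{\pi\ell}-1$ is an integer. A block of type $n$ at position
$a$ is the trapezoid
$$B=\{a\le x\le a+\ell,\ \ 1\le y\le1+\min(h,\,x-a,\,a+\ell-x)\}.$$
We will place blocks on top of $\Sigma$ from left to right, with gaps of
length between $1$ and $2$. Define $s:\R\to\R$ to be the identity off the
intervals $(a,a+\ell)$, to equal $x-b$ on $[a+C_1,a+\ell-C_1]$, and to be
linear on the two remaining pieces of each interval. Its slopes lie in
$[1/2,3/2]$.

Let $Y$ be the union of $\Sigma$ and the blocks, with the upper boundary
point over $x$ glued to the point $s(x)$ of the real axis. Along the middle
of a block, $Y$ is isometric to a piece of the cylinder $Z$ of the
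corresponding layering. Let $t$ be $y$ divided by the height of $Y$ over
$x$. The map
$$x+iy\mapsto\exp2\pi\big((1-t)x+ts(x)+it\big)$$
is uniformly bi-Lipschitz from $Y$ onto $\C\setminus\{0\}$ with the
logarithmic metric. We use it to identify the two.

\emph{Filling a block.} The base of $B$ is attached where
$\Theta=-e^{\pi x}$, and the rest of $\partial B$ is attached where
$\Theta=e^{\pi s(x)}$. On these two arcs define, respectively,
$$\theta=\pi(e^{\pi(x-a)}-1)/L,\qquad\theta=-\pi(e^{\pi(s(x)-a)}-1)/L.$$
Up to translation, this parametrization of $\partial B$ does not depend on
$a$. As a function of arclength, $\theta$ has uniformly comparable
derivatives at points within distance $1$ of each other. The angles of $B$
are $\pi/4$ and $3\pi/4$, so a thin collar has uniformly bi-Lipschitz
coordinates $(e,e')$, where $e$ is arclength and $e'$ is depth. Continue
$\theta$ increasingly around $\partial B$, and set
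$$E=\exp i\Big(\frac{\theta(e+e')+\theta(e-e')}2
+i\,\frac{\theta(e+e')-\theta(e-e')}2\Big).$$
The dilatation quotient of $E$ in these coordinates is the ratio of
$\theta'(e+e')$ and $\theta'(e-e')$, so $E$ is uniformly quasiconformal.

Let $c\ge m_n$ be large. Tile the plane by rectangles \eqref{rect} for
$\eps=\eps_n$, all of length $\pi\lfloor\sqrt c\rfloor$. For the $j$th band,
pull this tiling back by $z\mapsto ce^{-i\vartheta_j/2}(z-a)$, and keep the
tiles that lie in the interiors of both the band and $B$. Apply Lemma
\ref{fill} to these tiles, with the finite versions of $v$ from Section
\ref{example}. As $c\to\infty$, the area of the uncovered part of $B$ and of
the end squares tends to $0$. So we can fix $c$, and then $r$, so that for
all large $N$
\begin{equation}\label{good}
u(z)=A\big(v(ce^{-i\vartheta_j/2}(z-a))\big),\qquad|u(z)|\le N/2
\end{equation}
holds on the $j$th band for every $j$, outside a subset of $B$ of area less
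than $1/(2m_n)$. We also make sure that the set where \eqref{good} holds
contains a critical point of $v$.

\emph{Placing the blocks.} Take $N\in4L\Z$ large, and put
$$\alpha=\pi Nd(N)/L\in2\pi\Z,\qquad a=\pi^{-1}\log\alpha.$$
Then the block is attached along $\alpha\le|\Theta|\le\alpha+\pi Nd$. Since
$d\to\infty$, for large $N$ we have $n\le N\le\alpha$, and the set
\begin{equation}\label{layer}
\{z\in\Sigma:\ a\le x\le a+\ell,\ \im\Theta\le2N\}
\end{equation}
has area less than $1/(2m_n)$. Consecutive values of $\alpha$ eventually have
ratio at most $3$. So every unit interval far enough to the right contains an
allowed position for a block of type $n$.

Start with a block of type $1$. Keep adding blocks of the current type, with
gaps of length between $1$ and $2$, until the next type is allowed at all
later positions. If $a_n$ is the position of the first block of type $n$, we
also wait long enough that $a_n\ge n(a_{n-1}+\ell_n)$.

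\emph{The map.} Fix a bi-Lipschitz map $J$ of the closed upper half-plane
onto its part outside $\D$. We take $J$ to be the identity for $|w|\ge2$ and
on $\R\setminus(-1,1)$, and to satisfy $J(x)=e^{i\pi(1-x)/2}$ on $[-1,1]$.
Extend $J$ to $\C\setminus[-1,1]$ by reflection. The circle map
$$\Gamma(e^{\pm i\vartheta})=e^{\pm i\pi(1-\cos\vartheta)/2},\qquad
0\le\vartheta\le\pi,$$
is quasisymmetric. Extend it to a quasiconformal self-map of $\overline\D$
with $\Gamma(w)=\sin w$ for $|w|\le1/2$. As $\zeta$ approaches the real axis
from above, $J(\cos\zeta)$ has boundary values $\Gamma(e^{-i\zeta})$.

Let $\Ch_N$ be the Chebyshev polynomial, so that $\Ch_N(\cos\zeta)=\cos N\zeta$.
For each block, put $\zeta=(\Theta\mp\alpha)/N$ on the two parts of $\Sigma$
where $\alpha\le\pm\re\Theta\le\alpha+\pi Nd$. Define
$$g=\begin{cases}
\Ch_N(\Gamma(u/N))&\text{on the block,}\\
\Ch_N(J(\cos\zeta))&\text{on these two parts of $\Sigma$,}\\
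\cos\Theta&\text{on the rest of $\Sigma$.}
\end{cases}$$
The first two formulas agree on $\partial B$, where $\zeta=-d\theta$. The
last two agree when $\re\zeta\in\pi\Z$ or $\im\zeta\ge2$, because
$\alpha\in2\pi\Z$. Near the origin of $\C$ we have $g=\cos\sqrt z$. So $g$ is
a quasiregular map of the plane. Since $4$ divides $N$, we have $g=\cos u$
where $|u|\le N/2$.

The critical values of $\Ch_N$ are $\pm1$, and those of $u$ are sent to $\pm1$
or $\cos\eps_n$. The maps $\Gamma(u/N)$ and $J(\cos\zeta)$ fit together to a
local homeomorphism across $\partial B$, except possibly at the two ends of
the base, where $g=1$. So the critical values of $g$ are as stated.

If $j\pi$ is a value of $|\Theta|$ in a gap, then the set $|\re\Theta|=j\pi$
is a curve that separates $Y$. On it, $g=(-1)^j\cosh(\im\Theta)$. On the side
of this curve that contains the earlier blocks, $g$ tends to infinity at
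infinity. A path to infinity on which $g$ is bounded must therefore cross
infinitely many of these curves, of both parities. Hence $g$ has no finite
asymptotic value.

\emph{The order.} Fix $\psi$, and regard $\phi$ as a map on $Y$. From here
on, constants may depend on $\psi$. For large $n$, both $\psi$ and $\phi$ are
$n$-quasiconformal, $\psi$ is conformal on $\{|w|>n\}$, and
$|k_{\eps_n}(\psi)|\le1-1/n$.

Consider a block of type $n$. At points of $\Sigma$ below it and outside
\eqref{layer}, we have $g=\cos\Theta$ and $|g|\ge\sinh2N>n$, so $\phi$ is
conformal there. Together with \eqref{good}, this shows that Lemma
\ref{average} applies, in the coordinate $z-a$, at each
$x_0\in[a,a+\ell]$ farther than $2(m_n+C_1)$ from the endpoints. Put
$c_n=1+\re\omega_n(k_{\eps_n}(\psi))$. By \eqref{approx},
$$\log|\phi(x_0+1)|-\log|\phi(x_0)|=\pi c_n+O(1/n)$$
at these points. At all other points the left side is $O(1)$, by
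quasisymmetry. The other points make up a fraction $O(1/n)$ of a block and
the gap following it, and $\ell_n\le a_n/n$. Summing, we get
$$\log|\phi(x)|=\pi\int_{a_1}^xc(t)\,dt+o(x),\qquad
c(t)=c_n\ \text{ on }[a_n,a_{n+1}).$$
Since $a_{n+1}/a_n\to\infty$, it follows that
$\liminf_x\log|\phi(x)|/(\pi x)=\liminf_nc_n$.

Finally, $|\Ch_N|\le4^N$ on $\overline\D_2$, and $N\le\alpha$. Hence
$\log|g|\le Ce^{\pi x}$ at all points of $Y$ over $x$. On the other hand,
$g(x+i/2)=\cosh e^{\pi x}$. By the quasisymmetry of $\phi$ and the H\"older
continuity of $\psi$,
$$\log\log M(|\phi(x)|,f_\psi)=\pi x+O(1).$$
This proves \eqref{formula}.
\end{proof}

\section{Every allowed order occurs}\label{final}

First we dispose of infinite order. Proposition \ref{construct} gives
functions $f$ in each class $\cS_n$, $n\ge3$. If $f(c)=1$, then $f(c+e^z)$
has the same singular set and has infinite order.

\begin{proof}[Proof of Theorem \ref{T3}]
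Proposition \ref{envelope} shows that (1) implies (3). Assume (2), and fix
$\lambda_0$. For each $r>|\lambda_0|$, the same proposition gives a
holomorphic map $\omega:\D_r\to\overline\D$ such that
$1+\re\omega\ge1/\varrho$, with equality at $\lambda_0$. A limit as $r\to1$
is a Schur function with the same properties. This gives (3).

Now assume (3). If $\inf_\cF\re\omega(0)=-1$, then $\varrho\equiv\infty$ by
Harnack's inequality, and a constant family will do. Otherwise, let
$(\omega_n)$ list each member of a countable dense subset of $\cF$ infinitely
often.

For (1), apply Proposition \ref{construct} with $\eps_n\to0$. With
$\psi_\lambda$ as in \eqref{stretch}, the functions $f_{\psi_\lambda}$ form a
holomorphic family in $\cB$. By Lemma \ref{limits},
$k_{\eps_n}(\psi_\lambda)\to\lambda$. Schur functions are equicontinuous, so
\eqref{formula} gives $\rho(f_{\psi_\lambda})=\varrho(\lambda)$.

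For (2), use Lemma \ref{limits} and Rouch\'e's theorem to choose $\eps$ so
small that $\lambda\mapsto k_\eps(\psi_\lambda)$ has a holomorphic right
inverse $\iota:\D_r\to\D$. Apply Proposition \ref{construct} with
$\eps_n\equiv\eps$. The functions $f_{\psi_{\iota(\lambda)}}$ form a
holomorphic family in $\cS_3$, and by \eqref{formula} their orders are
$\varrho(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The conditions are necessary by Corollaries \ref{necessary} and
\ref{strictcor}, applied in both directions. Conversely, let $\omega$ be the
automorphism of $\D$ that fixes $\pm1$ and has $\omega(0)=1/\rho_1-1$. Then
$\omega(\lambda)=1/\rho_2-1$ for the real number $\lambda$ defined by
$$\frac{1-\lambda}{1+\lambda}=\frac{2\rho_2-1}{2\rho_1-1}.$$
Apply Theorem \ref{T3} with $\cF=\{\omega\}$. In $\cB$, the functions $f_0$
and $f_\lambda$ are $\frac{1+|\lambda|}{1-|\lambda|}$-equivalent. In $\cS_3$
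they are $\frac{r+|\lambda|}{r-|\lambda|}$-equivalent, where $r<1$ is as
close to $1$ as we wish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Corollary \ref{necessary}, only the listed sets can occur. To realize them
in $\cS_n$, take a sequence $(\eps_j)$ that has exactly $n-2$ distinct values
and is eventually equal to some $\eps$. Let $f=f_{\mathrm{id}}\in\cS_n$ be
given by Proposition \ref{construct}. By \eqref{isotopy}, every function
equivalent to $f$ is, up to an affine change of variable, some $f_\psi$ with
$\psi$ conformal near infinity. So \eqref{formula} determines $\cO(f)$. The
constant choice $\omega_j\equiv1/\rho_1-1$ gives $\cO(f)=\{\rho_1\}$ for any
finite $\rho_1\ge1/2$.

For the intervals, put $b_j=4^{j^2}$ and
$$\omega_*(k)=\prod_{j\ge1}\frac{b_j-\sigma}{b_j+\sigma},\qquad
\sigma=\frac{1-k}{1+k}.$$
Then $|\omega_*|<1$ in $\D$, and $\omega_*=(-1)^j+o(1)$ uniformly on
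$|\sigma|=\sqrt{b_jb_{j+1}}$. By Lemma \ref{limits}, the path
$\lambda\mapsto k_\eps(\psi_\lambda)$, $-1<\lambda\le0$, crosses all but
finitely many of these arcs. Hence the set of values of
$\re\omega_*(k_\eps(\psi))$ is exactly $(-1,1)$.

Given $1/2\le\rho_1<\rho_2\le\infty$, define the Schur function
$$\omega_{\rho_1,\rho_2}=\frac{1+\omega_*}{2\rho_1}
+\frac{1-\omega_*}{2\rho_2}-1.$$
Taking every $\omega_j$ equal to it gives $\cO(f)=(\rho_1,\rho_2)$. If
$\rho_1>1/2$, let $\omega_j$ alternate between $\omega_{1/2,\rho_2}$ and the
constant $1/\rho_1-1$. This gives $\cO(f)=[\rho_1,\rho_2)$.
\end{proof}

\end{document}
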